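\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\bA}{\mathbb A}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\bf\Large Hydrodynamic Limit and Macroscopic Fluctuation Theory\\ for Interacting Quantum Particle Systems with Dephasing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider hard-core quantum particles on a lattice of any dimension, with a finite-range number-conserving Hamiltonian and on-site dephasing of any fixed strength. The XXZ chain is an example. These systems are neither reversible nor, in general, of gradient type, and the noise does not move particles. We prove that the Green--Kubo formula converges, that the density follows a non-linear diffusion equation, and that its measured path satisfies a large deviation principle whose rate function is the action of Macroscopic Fluctuation Theory. For chains between two reservoirs we prove Fick's law.
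\end{abstract}

\section{Introduction}

\emph{Macroscopic Fluctuation Theory} (MFT) describes a diffusive system by a diffusivity and a mobility, and assigns a quadratic \emph{action} to every density path~\cite{MFT}. Kaiser, Jack and Zimmer~\cite{KJZ} asked how this action arises from its microscopic counterpart, the relative entropy between path measures. For reversible lattice gases of gradient type they proved a lower bound, and convergence along tilted processes, assuming that the path measures concentrate. They left open how to prove concentration, how to pass to large deviations, and whether anything similar is possible without detailed balance.

The last question is most pressing when transport is caused by Hamiltonian dynamics, so that it comes entirely from the antisymmetric part of the generator. We answer all three questions for a class of such systems: interacting quantum lattice gases with \emph{dephasing}, a noise which destroys coherences and leaves every occupation number unchanged. The interaction is arbitrary apart from a non-degeneracy condition on the hopping, and no parameter is small. We prove the Green--Kubo formula (Theorem~\ref{thm:GK}), a large deviation principle with the MFT action (Theorem~\ref{thm:LDP}), the hydrodynamic limit (Theorem~\ref{thm:hydro}) and Fick's law (Theorem~\ref{thm:Fick}).

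Dephasing is a standard model of diffusive quantum transport. Rigorous diffusion results exist for one particle in a noisy potential~\cite{KS}, and the free-fermion chain is exactly solvable~\cite{Z1,MEP}. For the interacting XXZ chain, diffusion was observed numerically in~\cite{Z2}, and expansions at strong noise lead to classical exclusion processes~\cite{CB,BBJ}. The relation between noisy quantum systems and MFT is discussed in~\cite{Bernard,MDGV}. To our knowledge, none of the four theorems was known for an interacting Hamiltonian at fixed dephasing strength. The Euler equations were derived from quantum dynamics under ergodicity assumptions in~\cite{NY}. The closest classical results concern oscillator chains: see~\cite{BO} for the Green--Kubo formula with velocity flips, and~\cite{OS} for equilibrium fluctuations with a noise that satisfies a sector condition.

Our strategy is Varadhan's non-gradient method~\cite{V}, with correctors that are uniform in the density as in~\cite{FUY}, combined with the exponential tilting of~\cite{KOV,Q,QRV}. Two features require new arguments. First, the Dirichlet form of the noise vanishes on all functions of the occupation numbers, so it yields neither a spectral gap nor a two-block estimate. We recover the missing control from the equation, in the spirit of hypocoercivity~\cite{DMS}. The loss in this step is just small enough for a truncation in the degree, of the kind used in~\cite{LY,SVY}; related graded estimates were used for the regularity of transport coefficients in~\cite{LOV}. Second, there is no Girsanov formula. We replace it by differential inequalities for the Schatten $p$-norms of a tilted state, with $p$ slightly above or slightly below $1$. Differentiating such norms is familiar from hypercontractivity~\cite{OZ}.

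Some problems remain open. The noise is essential, only one conserved quantity is treated, and the large deviation lower bound is proved for initial profiles bounded away from $0$ and $1$.

Section~\ref{sec:setting} describes the systems and Section~\ref{sec:results} states the results. Section~\ref{sec:cell} treats the cell problem in equilibrium, and Section~\ref{sec:proofs} contains the proofs out of equilibrium.

\section{Quantum Particle Systems}\label{sec:setting}

\subsection{Dynamics on the Discrete Torus}

Each site $x\in\mathbb Z^d$ carries a copy of $\mathbb C^2$ with basis $|0\rangle,|1\rangle$. Put $b_x=|0\rangle\langle1|$, $n_x=b_x^*b_x$ and $Z_x=2n_x-1$. Configurations $\eta$ label the product basis $|\eta\rangle$, and diagonal operators are identified with functions of $\eta$. Let $\cA$ be the algebra of local operators that commute with the particle number. We write $\tau_x$ for translations and $\nabla_kF=\tau_{e_k}F-F$. Set
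\[
\Pi_xF=\tfrac12(F+Z_xFZ_x),\qquad \Pi=\textstyle\prod_x\Pi_x .
\]
We call $F$ \emph{off-diagonal} if $\Pi F=0$, and \emph{off-diagonal at $x$} if $\Pi_xF=0$. Let $\cA^o\subset\cA$ be the off-diagonal elements. If $\prod_{y\in U}\Pi_yF=0$, then by telescoping $F$ is a sum of $|U|$ operators of no larger norm, each off-diagonal at a site of $U$.

Fix $\gamma>0$ and a self-adjoint $h\in\cA$ acting on a cube $Q$. Put $h_z=\tau_zh$, $Q_z=Q+z$ and $H=\sum_zh_z$. The generator is
\[
\cL=A+\gamma S,\qquad A=\sum_zA_z,\quad A_z=i[h_z,\cdot\,],\qquad S=\sum_x(\Pi_x-1).
\]
On the torus $\mathbb T_N^d$, in diffusive time, a density matrix evolves by
\begin{equation}\label{eq:master}
\dot\sigma_t=N^2\cL^\dagger\sigma_t,\qquad \cL^\dagger=-A+\gamma S .
\end{equation}
For a nearest-neighbour bond $\beta$, let $\eta^\beta$ be $\eta$ with the two values on $\beta$ exchanged, and let $s_\beta f(\eta)=f(\eta^\beta)$. Our only assumption is
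\begin{equation}\label{eq:H}
t_\beta(\eta):=\langle\eta^\beta|H|\eta\rangle\ne0\quad\text{whenever }\eta^\beta\ne\eta .
\end{equation}

The diagonal product states $\mu_\rho$ of density $\rho$ are invariant, and they are traces on $\cA$. We write $\hat F(\rho)=\mu_\rho(F)$, which is a polynomial, and $\kappa(\rho)=\rho(1-\rho)$. The \emph{current} is $j=i[h,\sum_yy\,n_y]\in(\cA^o)^d$.

\subsection{Path Measures on the Microscopic Scale}\label{sec:paths}

Let $\mathcal M$ be the set of measurable profiles $\mathbb T^d\to[0,1]$, with a metric for the weak topology. The empirical profile $\pi(\eta)\in\mathcal M$ equals $\eta_x$ on $x/N+[0,1/N)^d$.

To obtain a path we measure the density. Partition $\mathbb T_N^d$ into cells of diameter $o(N)$; single sites are allowed. Fix $T>0$ and times $t_i=iT/M$, $0\le i\le M$, where $M\to\infty$ and $M=o(N)$. At each $t_i$ we measure the particle numbers of all cells. If $P_a$ is the projection belonging to the outcome $a$, then $(a_0,\dots,a_M)$ has probability
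\[
\Tr\bigl(\mathcal P_{a_M}\mathcal T\cdots\mathcal P_{a_1}\mathcal T\mathcal P_{a_0}\sigma_0^N\bigr),\qquad \mathcal P_a\sigma=P_a\sigma P_a,\quad\mathcal T=e^{N^2(T/M)\cL^\dagger}.
\]
Each outcome determines the cell average $\bar\pi$ of $\pi$. Linear interpolation in time gives a random path, whose law on $C([0,T];\mathcal M)$ we denote by $\mathbb P_N$.

\subsection{Macroscopic Quantities}

The mobility matrix $\chi(\rho)$ is defined in Theorem~\ref{thm:GK}. The diffusivity is given by the Einstein relation $D=\chi/\kappa$, and $\phi(\rho)=\int_0^\rho D$. For a path $\rho$ and $G\in C^\infty([0,T]\times\mathbb T^d)$ let
\[
\cI_G(\rho)=\int\rho_TG_T-\int\rho_0G_0-\iint\bigl[\rho\,\partial_tG+\phi(\rho):\nabla^2G+\nabla G\cdot\chi(\rho)\nabla G\bigr].
\]
The \emph{MFT action} is $\bA(\rho)=\sup_G\cI_G(\rho)$ if $\nabla\rho\in L^2([0,T]\times\mathbb T^d)$, and $+\infty$ otherwise. In the notation of~\cite{KJZ},
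\[
\bA(\rho)=\frac14\int_0^T\bigl\|\dot\rho_t-\nabla\cdot(D(\rho_t)\nabla\rho_t)\bigr\|^2_{-1,\chi(\rho_t)}\,dt .
\]
Weak solutions are always paths in $C([0,T];\mathcal M)$ with $\nabla\rho\in L^2$.

\section{Statement of the Results}\label{sec:results}

Throughout this section we assume~\eqref{eq:H}.

\subsection{Transport Coefficients}

\begin{theorem}[Green--Kubo formula]\label{thm:GK}
Let $\rho\in(0,1)$, $a\in\mathbb R^d$ and $J_N=\sum_{x\in\mathbb T_N^d}\tau_x(a\cdot j)$. The limit
\[
a\cdot\chi(\rho)a=\lim\frac1{N^d}\int_0^\infty e^{-\lambda t}\mu_\rho\bigl(J_N\,e^{t\cL}J_N\bigr)\,dt
\]
exists as $N\to\infty$ and $\lambda\downarrow0$ in any manner. The symmetric matrix $\chi$ extends to a Lipschitz function on $[0,1]$, and $c\,\kappa\le\chi\le C\kappa$ for some constants $c,C>0$.
\end{theorem}

\subsection{The Systems on the Hydrodynamic Scale}

\begin{theorem}[Large deviations]\label{thm:LDP}
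Let $\rho^\circ\in\mathcal M$, and let the states $\sigma_0^N$ be supported on configurations with $\operatorname{dist}(\pi(\eta),\rho^\circ)=o(1)$. Put $I(\rho)=\bA(\rho)$ if $\rho_0=\rho^\circ$, and $I(\rho)=+\infty$ otherwise. Then $I$ has compact level sets and
\[
\limsup_{N\to\infty}N^{-d}\log\mathbb P_N(\mathcal C)\le-\inf_{\mathcal C}I\qquad\text{for all closed }\mathcal C .
\]
If $\rho^\circ$ is bounded away from $0$ and $1$, then also
\[
\liminf_{N\to\infty}N^{-d}\log\mathbb P_N(\mathcal U)\ge-\inf_{\mathcal U}I\qquad\text{for all open }\mathcal U .
\]
\end{theorem}

The convergence of actions sought in~\cite{KJZ} follows. Let $\mathcal H$ denote relative entropy.

\begin{corollary}
In the setting of Theorem~\ref{thm:LDP}, any path measures $\mathbb Q_N\to\delta_\rho$ satisfy $\liminf N^{-d}\mathcal H(\mathbb Q_N|\mathbb P_N)\ge I(\rho)$. If $\rho^\circ$ is bounded away from $0$ and $1$ and $I(\rho)<\infty$, then $N^{-d}\mathcal H(\mathbb Q_N|\mathbb P_N)\to I(\rho)$ for some such sequence.
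\end{corollary}

\begin{proof}
Apply $\mathcal H(\mathbb Q|\mathbb P)\ge-\mathbb Q(\mathcal U)\log\mathbb P(\mathcal U)-\log2$ to small balls around $\rho$. For the second claim, condition $\mathbb P_N$ on balls that shrink slowly to $\rho$.
\end{proof}

The next theorem involves no intermediate measurements and no further condition on the initial state.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Let $\sigma_t^N$ solve~\eqref{eq:master}. Suppose that $\pi(\eta)\to\rho^\circ$ in probability when $\eta$ has law $\langle\eta|\sigma_0^N|\eta\rangle$. Then for every $t>0$, $\pi(\eta)\to\rho_t$ in probability when $\eta$ has law $\langle\eta|\sigma_t^N|\eta\rangle$, where $\rho$ is the unique weak solution of
\begin{equation}\label{eq:hydro}
\dot\rho=\nabla\cdot\bigl(D(\rho)\nabla\rho\bigr),\qquad\rho_0=\rho^\circ .
\end{equation}
\end{theorem}

\subsection{Chains between Two Reservoirs}

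Let $d=1$ and $\rho_\pm\in(0,1)$. On $\{1,\dots,N\}$ let $H_N$ be the sum of the $h_z$ with $Q_z\subset[1,N]$, and assume that $H_N$ also satisfies~\eqref{eq:H} for large $N$. Put $\cL_N=i[H_N,\cdot\,]+\gamma S+\mathcal B_1^{\rho_-}+\mathcal B_N^{\rho_+}$, where
\[
\mathcal B_x^rF=r\bigl(b_xFb_x^*-\tfrac12\{b_xb_x^*,F\}\bigr)+(1-r)\bigl(b_x^*Fb_x-\tfrac12\{b_x^*b_x,F\}\bigr).
\]
Since $\mathcal B_x^rn_x=r-n_x$, the mean current in a stationary state $\sigma^N$ is $\mathcal J_N=\rho_--\Tr\sigma^Nn_1$.

\begin{theorem}[Fick's law]\label{thm:Fick}
For any sequence of stationary states, $\lim_{N\to\infty}N\mathcal J_N=\int_{\rho_+}^{\rho_-}D(\rho)\,d\rho$.
\end{theorem}

\subsection{Example}\label{sec:example}

The XXZ chain has $h=\mathsf t\,(b_0^*b_1+b_1^*b_0)+\mathsf u\,n_0n_1$ with real $\mathsf t\neq0$ and $\mathsf u$. All four theorems apply to it, and they apply to its analogue on $\mathbb Z^d$ except for Theorem~\ref{thm:Fick}. For $d=1$ and $\mathsf u\ne0$ we show in Section~\ref{sec:GKproof} that
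\begin{equation}\label{eq:XXZ}
\frac{\mathsf t^2}{\gamma+\mathsf u^2\rho(1-\rho)/(2\gamma)}\le D(\rho)<\frac{\mathsf t^2}\gamma,\qquad0<\rho<1 .
\end{equation}
Thus $D$ is not constant, and~\eqref{eq:hydro} is genuinely non-linear.

\section{The Cell Problem}\label{sec:cell}

Constants in this section do not depend on $\rho$.

\subsection{Exchanges and Graded Estimates}

Let $\theta_\beta\in\cA$ be the operator whose only non-zero entries are $\langle\eta^\beta|\theta_\beta|\eta\rangle=\bigl(2i\,\overline{t_\beta(\eta)}\bigr)^{-1}$, for $\eta^\beta\ne\eta$. For diagonal $f$ put $F=\theta_\beta(s_\beta f-f)$. Using $t_\beta(\eta^\beta)=\overline{t_\beta(\eta)}$ one finds $\Pi AF=s_\beta f-f$, while $SF=-2F$. Hence
\begin{equation}\label{eq:exchange}
s_\beta f-f=\cL F+g,\qquad g=2\gamma F-(1-\Pi)AF .
\end{equation}
Both $F$ and $g$ are off-diagonal, and they are self-adjoint if $f$ is real. Let $\cA^c=\{F\in\cA:\hat F\equiv0\}$, which contains $\cL\cA$ and all $\nabla_kF$. A diagonal element of $\cA^c$ has zero average over the permutations of a cube containing its support, so it is a sum of terms $s_\beta f-f$. Therefore
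\begin{equation}\label{eq:Ac}
\cA^c=\cA^o+\cL\cA^o .
\end{equation}

Fix $\rho\in(0,1)$. The four \emph{letters} are $1$, $\kappa^{-1/2}(n-\rho)$, $\kappa^{-1/4}b$ and $\kappa^{-1/4}b^*$. A \emph{string} $P$ is a finite product of letters at distinct sites, with as many $b$ as $b^*$. The strings form an orthonormal basis of $\cA$ for the norm $\|F\|_\mu^2=\mu_\rho(F^*F)$. The \emph{degree} of $P$ is its number of letters other than $1$, and $o(P)$ is its number of off-diagonal letters. Thus $SP=-o(P)P$.

A \emph{series} is a translation-invariant function $P\mapsto\psi_P$ on the strings $P\ne1$. Let $\langle\cdot,\cdot\rangle$ be the $\ell^2$ product over translation classes. An element $F\in\cA$ defines a finitely supported series, obtained by adding its coefficients within each class; constants and the $\nabla_kF$ give zero. Through $\psi(F)=\langle\psi,F\rangle$, series are the same as translation-invariant linear functionals on $\cA$ that vanish on $1$. Let $\psi_m$ be the part of degree $m$, and put
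\[
\|\psi\|_{\pm1}^2=\sum_{\text{classes with }o(P)>0}o(P)^{\pm1}|\psi_P|^2,\qquad
\cE(\psi)=\sum_{k=1}^d\ \sum_{P\text{ diagonal}}|\psi_{s_kP}-\psi_P|^2 ,
\]
where $s_k$ exchanges the sites $0$ and $e_k$, and the last sum runs over strings rather than classes. Finally let
\[
[\psi]_m^2=\|\psi_m\|_1^2+m^{-1}\cE(\psi_m).
\]
An element $w\in\cA^o$ annihilates the empty and the full configuration, so $\|w\|_{\pm1}\le C_w\sqrt\kappa$.

\begin{lemma}\label{lem:graded}
(a) The form $\langle\psi_l,A\psi'_m\rangle$ is skew-Hermitian, vanishes for $|l-m|>|Q|$, and satisfies
\[
|\langle\psi_l,A\psi'_m\rangle|\le C\sqrt m\,[\psi]_l\,[\psi']_m .
\]
The same holds for the derivative in $\rho$ of the matrix of $A$, with $C/\kappa$ in place of $C$.

(b) Finitely supported series are dense, for the seminorm $[\,\cdot\,]_m$, among the series of degree $m$ on which it is finite. The form therefore extends to these series.
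\end{lemma}

\begin{proof}
(a) The map $A_z$ acts on the word formed by the letters in $Q_z$ through a finite matrix with three properties.
\begin{itemize}\itemsep0pt
\item It is skew-Hermitian with norm at most $2\|h\|$, because $h$ commutes with the density matrix of $\mu_\rho$.
\item It has no entries between two diagonal words, because $[h,f]$ is off-diagonal for diagonal $f$.
\item It annihilates permutation-invariant combinations of diagonal words, including the word $1$, because these are functions of the particle number in $Q_z$.
\end{itemize}
Its derivative in $\rho$ has the same properties, with norm at most $C/\kappa$, since the derivative of a letter is a combination of letters with coefficients $O(1/\kappa)$. We use only these properties.

There is no contribution from two diagonal strings. If $P'$ occurs in $A_zP$, then both strings are non-trivial in $Q_z$, and one of them has an off-diagonal letter there. A string $P$ of degree $m$ takes part in at most $Cm$ such transitions, and has an off-diagonal letter in $Q_z$ in at most $Co(P)$ of them. Split the transitions according to which string has the off-diagonal letter, and apply the Cauchy--Schwarz inequality. This bounds the contribution of two off-diagonal parts by $C\sqrt m\|\psi_l\|_1\|\psi'_m\|_1$.

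Now let $f$ be a diagonal series, regarded as a formal sum of strings. Then $A_0f$ is unchanged if we subtract from $f$ its average over the permutations of $Q$. So the coefficients of $A_0f$ have square sum at most $C\cE(f)$. Every string in $A_0f$ has off-diagonal letters, all of them in $Q$, so each class contains at most $|Q|$ of these strings. Summing over classes gives $\langle Af,Af\rangle\le C\cE(f)$. This bounds the mixed terms.

(b) Only the diagonal part needs an argument. It is a translation-invariant function $f$ of $m$-point sets, and $\cE(f)$ is its Dirichlet energy modulo translations. For $m=1$ there is nothing to prove. For $\mathbf x\in(\mathbb Z^d)^m$ define an $m$-point set $\iota(\mathbf x)$ by taking the points in lexicographic order and moving each in direction $e_1$ to the first site not yet taken. No point moves by more than $m$, and distinct points do not move. The images of neighbouring tuples are joined by boundedly many exchanges, and each exchange is used boundedly often. Hence $f\circ\iota$ has finite Dirichlet energy on the lattice $(\mathbb Z^d)^m/\mathbb Z^d\cong\mathbb Z^{d(m-1)}$. By Plancherel's theorem it is a limit in energy of finitely supported functions. Symmetrise these and restrict them to tuples of distinct points.
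\end{proof}

\subsection{Existence and Uniqueness}

Let $w\in\cA^o$. A \emph{solution of the cell problem} with source $w$ is a linear functional $\psi$ on $\cA^c$ such that
\begin{equation}\label{eq:cell}
\|\psi\|_1<\infty,\qquad\psi(\nabla_kF)=0,\qquad-\psi(\cL F)=\langle w,F\rangle\qquad\text{for all }F\in\cA .
\end{equation}
Any linear extension of $\psi$ to $\cA$ with $\psi(1)=0$ is a series. The seminorms $[\psi]_m$ do not depend on the extension.

\begin{proposition}\label{prop:cell}
There is exactly one solution. It satisfies $\gamma\|\psi\|_1^2=\operatorname{Re}\psi(w)$ and $[\psi]_m\le Ce^{-c\sqrt m}\|w\|_{-1}$, where $C$ may depend on the degree of $w$.
\end{proposition}

\begin{proof}
Let $\psi$ be a solution. Apply it to~\eqref{eq:exchange}, with $\beta=\{0,e_k\}$ and $f$ a combination of diagonal strings of degree $m$. The degrees occurring in $F$ lie within a bounded distance of $m$. All strings in $F$ are off-diagonal exactly on $\beta$, so no two are translates and $\|F\|_1\le C\|f\|_\mu$. We bound $\psi(g)$ by Lemma~\ref{lem:graded}(a), applied to off-diagonal parts only. The supremum over $\|f\|_\mu\le1$ gives, for some constants $R\ge|Q|$ and $m_0$,
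\begin{equation}\label{eq:hypo}
[\psi]_m\le C\sum_{|l-m|\le R}\|\psi_l\|_1+C\|w\|_{-1}\mathbf 1_{\{m\le m_0\}} .
\end{equation}
By Lemma~\ref{lem:graded}(b) we may now take $F=\sum_{m\le r}\psi_m$ in~\eqref{eq:cell}. By skew-symmetry, only the terms of $A$ that cross degree $r$ contribute to the real part. For large $r$, Lemma~\ref{lem:graded}(a) and~\eqref{eq:hypo} give
\begin{equation}\label{eq:flux}
\Bigl|\gamma\sum_{m\le r}\|\psi_m\|_1^2-\operatorname{Re}\psi(w)\Bigr|\le C\sqrt r\sum_{|l-r|\le2R}\|\psi_l\|_1^2 .
\end{equation}
Since $\sum_l\|\psi_l\|_1^2<\infty$ and $\sum r^{-1/2}=\infty$, the right side tends to zero along a subsequence. This proves the energy identity, and hence $\|\psi\|_1\le\|w\|_{-1}/\gamma$. With~\eqref{eq:Ac}, uniqueness follows. For $T_r=\sum_{m>r}\|\psi_m\|_1^2$, the bound~\eqref{eq:flux} now gives $T_{r+2R}\le C\sqrt r\,(T_{r-2R-1}-T_{r+2R})$. Iterating, $T_r\le Ce^{-c\sqrt r}T_0$, and~\eqref{eq:hypo} yields the stated decay.

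For existence, work on the torus with $W=\sum_x\tau_xw$ and $u=(\lambda-\cL^\dagger)^{-1}W$. Put $\psi^{N,\lambda}(F)=\mu_\rho(u^*F)$. The operator $\cL^\dagger$ is also the adjoint of $\cL$ for $\|\cdot\|_\mu$. Since $W$ is off-diagonal and $\|W\|_\mu^2\le CN^d$, testing with $u$ gives
\[
\lambda\|u\|_\mu^2-\gamma\mu_\rho(u^*Su)\le CN^d .
\]
As $u$ is translation invariant, the off-diagonal coefficients of $\psi^{N,\lambda}$ are bounded in $\|\cdot\|_1$, and $\lambda|\psi^{N,\lambda}(F)|\le C_F\sqrt\lambda$. Moreover $\psi^{N,\lambda}(\lambda F-\cL F)=\langle w,F\rangle$ for large $N$. By~\eqref{eq:Ac} the functionals are pointwise bounded on $\cA^c$, and every limit point as $N\to\infty$, $\lambda\to0$ solves~\eqref{eq:cell}. By uniqueness the whole family converges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:GK}}\label{sec:GKproof}

Let $\psi^a$ be the solution with source $w=a\cdot j$. The Green--Kubo integral equals $\psi^{N,\lambda}(w)$, which is real. So it converges, and
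\[
a\cdot\chi a=\psi^a(a\cdot j)=\gamma\|\psi^a\|_1^2\le C\kappa|a|^2 .
\]
Define on $\cA^c$ the functional
\[
\Psi^a(F)=\psi^a(F)-\sum_y(a\cdot y)\,\mu_\rho\bigl((n_y-\rho)F\bigr).
\]
It agrees with $\psi^a$ on $\cA^o$. Since $A\sum_yy\,n_y=\sum_z\tau_zj$ and $\sum_y\mu_\rho((n_y-\rho)F)=\kappa\hat F'$,
\begin{equation}\label{eq:Psi}
\Psi^a(\cL F)=0,\qquad\Psi^a(\nabla_kF)=-a_k\kappa\hat F'(\rho).
\end{equation}
By~\eqref{eq:exchange}, $\nabla_kn_0=\cL F+g$ with a fixed $g\in\cA^o$. Hence $|a_k|\kappa=|\psi^a(g)|\le C\sqrt\kappa\,\|\psi^a\|_1$, which gives $\chi\ge c\kappa$.

For the Lipschitz bound let $|a|=1$. We indicate by a subscript the density at which coefficients are taken. Let $\psi=\psi^a$ at density $\rho$, and let $\psi'$ solve the cell problem for $\cL^\dagger$, that is, for the Hamiltonian $-H$, with the same source at a nearby density $\rho'$. By the decay in Proposition~\ref{prop:cell} each equation may be tested with the other solution:
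\[
\langle w_\rho,\psi'\rangle=-\langle\psi,\cL_\rho\psi'\rangle,\qquad\langle\psi,w_{\rho'}\rangle=-\langle\psi,\cL_{\rho'}\psi'\rangle .
\]
The case $\rho=\rho'$ shows that $\langle w_{\rho'},\psi'\rangle=a\cdot\chi(\rho')a$. Now $[\psi]_m+[\psi']_m\le C\sqrt\kappa\,e^{-c\sqrt m}$ and $\|w_\rho-w_{\rho'}\|_{-1}\le C|\rho-\rho'|/\sqrt\kappa$. Subtracting the two identities and using Lemma~\ref{lem:graded}(a) for $\partial_\rho A$ gives $|a\cdot(\chi(\rho)-\chi(\rho'))a|\le C|\rho-\rho'|$. \hfill$\square$

\paragraph{Proof of~\eqref{eq:XXZ}.}
Here $j=i\mathsf t(b_0^*b_1-b_1^*b_0)$ and $\langle j,j\rangle=2\mathsf t^2\kappa$. As a series, $Aj=v:=\mathsf{ut}(n_2-n_{-1})(b_0^*b_1+b_1^*b_0)$, with $\langle v,v\rangle=4\mathsf u^2\mathsf t^2\kappa^2$ and $\langle j,v\rangle=0$. The lower bound follows from $\langle j,j\rangle=-\psi^1(\cL j)\le\|\psi^1\|_1\|v-2\gamma j\|_{-1}$. Next, $\chi=\psi^1(j)\le\|\psi^1\|_1\|j\|_{-1}$ gives $D\le\mathsf t^2/\gamma$, with equality only if the off-diagonal part of $\psi^1$ is $j/(2\gamma)$. Since $H$ and $v$ are real symmetric matrices, $\cL v$ is off-diagonal. So equality would give $-\psi^1(\cL v)=\langle v,v\rangle/(2\gamma)\ne0=\langle j,v\rangle$, contradicting~\eqref{eq:cell}. \hfill$\square$

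\subsection{Fluctuation--Dissipation Decomposition}

\begin{proposition}\label{prop:FD}
For $\delta\in(0,1)$ there are self-adjoint $F^k,K^{kl}\in\cA$ and $g^k\in\cA^o$ with
\begin{equation}\label{eq:FD}
j^k+\cL F^k+\sum_l\nabla_lK^{kl}=g^k,
\end{equation}
such that for all $\rho\in(0,1)$ and all unit vectors $a$,
\[
\|a\cdot g\|_{-1}\le\delta,\qquad|a\cdot(\hat K-\phi)a|\le C\delta,\qquad\bigl|\gamma\|a\cdot F\|_1^2-a\cdot\chi a\bigr|\le C\delta .
\]
\end{proposition}

\begin{proof}
Let $\mathcal N=\cL\cA+\sum_l\nabla_l\cA$. We claim that $\cA^o\cap\mathcal N$ is dense in $\cA^o$ for the seminorm $\sup_\rho\|\cdot\|_{-1}$. String coefficients map $\cA^o$ into $C_0((0,1);\ell^2)$. So a continuous functional has the form $\Lambda=\int\psi_\rho\,m(d\rho)$, where $m$ is a finite measure on $(0,1)$ and the $\psi_\rho$ are off-diagonal series with $\|\psi_\rho\|_1\le1$. Suppose that $\Lambda$ vanishes on $\cA^o\cap\mathcal N$. Extend it to $\cA^c$ by zero on $\mathcal N$. By~\eqref{eq:Ac} we may write $w=\cL F_w+g_w$ for $w\in\cA^c$, with $F_w,g_w\in\cA^o$ linear in $w$ and $F_w=0$ for $w\in\cA^o$. Put $\psi_\rho(w)=\psi_\rho(g_w)$. We show that $\psi_\rho$ solves~\eqref{eq:cell} with zero source, for $m$-almost every $\rho$.

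Let $B=\prod_{i\le r}\tau_{y_i}B_i$ with fixed diagonal $B_i\in\cA$, and let the mutual distances of $0,y_1,\dots,y_r$ tend to infinity. The coefficients of $\psi_\rho$ on strings of diverging diameter tend to zero, by square summability. Since $wB=\cL(F_wB)-F_wAB+g_wB$, dominated convergence gives
\begin{equation}\label{eq:cluster}
\Lambda(wB)\to\int\psi_\rho(w)\prod_i\hat B_i(\rho)\,m(d\rho).
\end{equation}
Take $B=\prod_{i\le r}n_{y_i}$ and $F\in\cA$. Then $0=\Lambda((\cL F)B)+\Lambda(F\,AB)$. The last term is off-diagonal and tends to $r\int\rho^{r-1}\hat F\,\psi_\rho(An_0)\,dm$. This is zero, because the series of $An_0$ is that of $i[h,\sum_yn_y]=0$. Thus $\int\rho^r\psi_\rho(\cL F)\,dm=0$ for all $r\ge0$, and $\psi_\rho(\cL F)=0$ almost everywhere. Next, for diagonal $K$, apply the discrete product rule and~\eqref{eq:cluster} to $\Lambda(\nabla_l(KB))=0$:
\[
\int\bigl[\rho^r\psi_\rho(\nabla_lK)+r\rho^{r-1}\hat K(\rho)\,\psi_\rho(\nabla_ln_0)\bigr]\,m(d\rho)=0 .
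\]
The choice $K=n_0$ gives $\psi_\rho(\nabla_ln_0)=0$ almost everywhere, and then $\psi_\rho(\nabla_lK)=0$ for every $K$. As $\cA$ has countable dimension, one null set suffices. Proposition~\ref{prop:cell} gives $\psi_\rho=0$, and the claim follows from the Hahn--Banach theorem.

Approximating $j^k$ and taking self-adjoint parts, we obtain~\eqref{eq:FD} and the first bound. Normalise $\hat K(0)=0$. Applying $\Psi^a$ to~\eqref{eq:FD} gives $a\cdot(\chi-\kappa\hat K')a=\psi^a(a\cdot g)=O(\delta\sqrt\kappa)$. Since $\kappa^{-1/2}$ is integrable, the second bound follows. Applying $\psi^a$ gives $\langle a\cdot j,a\cdot F\rangle=a\cdot\chi a+O(\delta)$. Pairing with $a\cdot F$ gives $\gamma\|a\cdot F\|_1^2=\langle a\cdot F,a\cdot j\rangle+O(\delta\|a\cdot F\|_1)$. These two identities imply the third bound.
\end{proof}

For $F\in\cA$ put $\Omega F=(1-\Pi_0)\sum_y\tau_yF$, which is a finite sum. For $g\in\cA^o$ put $\tilde g=(-S)^{-1}g$. For self-adjoint $F$ and $g$,
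\begin{equation}\label{eq:Omega}
\mu_\rho\bigl((\Omega F)^2\bigr)=\|F\|_1^2,\qquad\mu_\rho\bigl((\Omega\tilde g)^2\bigr)=\|g\|_{-1}^2,\qquad\sum_x\tau_xg=\sum_x\tau_x\Omega\tilde g .
\end{equation}

\section{Proofs of the Non-Equilibrium Results}\label{sec:proofs}

Error terms for operators refer to the operator norm. Their constants may depend on all fixed data, but not on $N$ or on the state.

\subsection{A Differential Inequality for Tilted States}

For a density matrix $\nu$ let $d_x=\|[\nu^{1/2},Z_x]\|_2$, the Hilbert--Schmidt norm. If $g$ is self-adjoint and off-diagonal at $x$, then
\begin{equation}\label{eq:hell}
|\Tr\nu g|\le d_x\,(\Tr\nu g^2)^{1/2}.
\end{equation}
Indeed, with $U=\nu^{1/2}$ and $U'=Z_xUZ_x$ we have $2\Tr\nu g=\Tr(U-U')Ug+\Tr U'(U-U')g$, and we apply the Cauchy--Schwarz inequality.

A \emph{$k$-body sum} is an operator $F=\sum_iF_i$ in which each $F_i$ acts on at most $k$ sites, at arbitrary distances. Its \emph{mass} is $\sum_i\|F_i\|$. Its \emph{local norm} $|F|$ is the maximum over $x$ of the mass of the terms acting on $x$. A commutator with $F$ turns an $m$-body sum into an $(m+k)$-body sum and multiplies its mass by at most $2m|F|$. Since $\prod_{i<r}(m+ik)\le r!\,2^m(2k)^r$, the commutator series below converge geometrically for large $N$.

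We call $(\Gamma_t,F_t)$ \emph{admissible} if, with $k$ and $C$ independent of $N$, the following hold. The operator $F_t$ is a self-adjoint $k$-body sum with $|F_t|+|\dot F_t|\le C$. The operator $\Gamma_t$ is a real polynomial of degree at most $k$ in $\eta$, with $|\dot\Gamma_t|\le C$. Rearranging the particles in a cube $Q_z$ changes $\Gamma_t$ by a polynomial of mass at most $C/N$. Put $\omega_x=(1-\Pi_x)F_t$. For $0<\alpha\le\frac12$ and bounded self-adjoint operators $g_x$, with $g_x$ off-diagonal at $x$, define
\[
\mathcal R_\pm=\dot\Gamma+N^2\cL\Gamma+N\cL F-N\sum_xg_x+\sum_x\Bigl[(\gamma\pm C_0\alpha)\,\omega_x^2\pm\frac{C_0}\alpha\,g_x^2\Bigr].
\]

\begin{lemma}\label{lem:schatten}
There is $C_0=C_0(\gamma)$ with the following property. Let $\sigma_t>0$ solve~\eqref{eq:master}, let $X_t=V\sigma_tV^*$ with $V=e^{F/2N}e^{\Gamma/2}$, and let $1/p=1\mp\alpha$. Then
\[
\pm\frac d{dt}\log\|X_t\|_p\le\|\mathcal R_\pm\|+O(N^{d-1}),\qquad\text{where }\|X\|_p=(\Tr X^p)^{1/p}.
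\]
\end{lemma}

\begin{proof}
Put $H'=VHV^{-1}$, $Z'_x=VZ_xV^{-1}$ and $\nu=X^p/\Tr X^p$. Since $\dot VV^{-1}=\dot\Gamma/2+O(N^{d-1})$,
\[
\frac d{dt}\log\|X\|_p=\Tr\nu\bigl(\dot\Gamma-iN^2(H'-H'^*)\bigr)+\frac{\gamma N^2}2\sum_x\Bigl(\frac{\Tr X^{p-1}Z'_xXZ_x'^*}{\Tr X^p}-1\Bigr)+O(N^{d-1}).
\]
Expand $Vh_zV^{-1}$ in commutators with $\Gamma$ and $F/N$. The terms of order $r$ have mass at most $C(C/N)^r$, and they are self-adjoint for even $r$. Hence $-iN^2(H'-H'^*)=N^2A\Gamma+NAF+O(N^{d-1})$.

Next, $Z'_x=Z_x+N^{-1}\omega_xZ_x+N^{-2}Y_x+O(N^{-3})$ with $Y_x$ self-adjoint. The identity $Z_x'^2=1$ gives $\{Z_x,Y_x\}=\omega_x^2$, so
\[
Z_x'^*Z'_x=1-\frac{2\omega_x}N+\frac{2\omega_x^2}{N^2}+O(N^{-3}),\qquad Z'_xZ_x'^*=1+\frac{2\omega_x}N+\frac{2\omega_x^2}{N^2}+O(N^{-3}).
\]
Let $s=1-1/p=\pm\alpha$. In an eigenbasis of $\nu$, the fraction above equals $\sum_{i,l}\nu_i^s\nu_l^{1-s}|(Z'_x)_{il}|^2$. The weighted arithmetic--geometric mean inequality, applied to $\sqrt{\nu_i\nu_l}$ and $\nu_l$ with weights $2s$ and $1-2s$, gives
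\[
\nu_i^s\nu_l^{1-s}\le s\nu_i+(1-s)\nu_l-s\bigl(\sqrt{\nu_i}-\sqrt{\nu_l}\bigr)^2
\]
for $0<s\le\frac12$, and the reverse inequality for $s<0$. Since $SF=-\sum_x\omega_x$ and $S\Gamma=0$, we obtain
\begin{multline*}
\pm\frac d{dt}\log\|X\|_p\le\pm\Tr\nu\Bigl(\dot\Gamma+N^2\cL\Gamma+N\cL F+\gamma\sum_x\omega_x^2\Bigr)\\
+\gamma\alpha\sum_x\Bigl(2N\Tr\nu\omega_x-\frac{N^2}2\|[\nu^{1/2},Z'_x]\|_2^2\Bigr)+O(N^{d-1}).
\end{multline*}
Moreover $N^2\|[\nu^{1/2},Z'_x]\|_2^2\ge\frac12N^2d_x^2-4\Tr\nu\omega_x^2-O(1/N)$. Add and subtract $N\sum_x\Tr\nu g_x$. By~\eqref{eq:hell} and Young's inequality, the negative terms $-\frac14\gamma\alpha N^2d_x^2$ absorb $2\gamma\alpha N|\Tr\nu\omega_x|$ and $N|\Tr\nu g_x|$, at a cost $C\Tr\nu(\alpha\omega_x^2+\alpha^{-1}g_x^2)$. So the right side is at most $\pm\Tr\nu\mathcal R_\pm+O(N^{d-1})$.
\end{proof}

\subsection{Exponential Estimates}

Let $\rho^\eps$ be the convolution of $\rho$ with a smooth probability kernel supported in a ball of radius $\eps$. We consider functionals
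\[
v(t,\rho)=\int\bigl[v_0(t,u)\rho(u)+v_1(t,u,\rho^\eps(u))\bigr]du,
\]
where $v_0$ and $v_1$ are smooth and $v_1$ is a polynomial in its last argument.

\begin{lemma}\label{lem:weights}
Let $G$ be smooth and $\Gamma_t=\sum_xG(t,x/N)n_x$. Suppose that $\|\mathcal R_\pm+N^dv(t,\pi)\|\le N^d(r(t)+o(1))$ for some admissible $F$ and some $g_x$. Then
\[
\pm\frac1{N^d}\log\mathbb E_N\exp N^d\Bigl[\int\rho_tG_t-\int\rho_sG_s+\frac TM\sum_{s<t_i\le t}v(t_i,\rho_{t_i})\Bigr]\le\int_s^tr+\alpha\log2+o(1),
\]
uniformly in the initial state and in the measurement times $s<t$.
\end{lemma}

\begin{proof}
By continuity we may assume that the state at time $s$ is positive definite. Multiply it by the weight $e^{-N^d\int\bar\pi G_s}$. At each later measurement apply
\[
\sigma\mapsto\sum_ae^{N^d(T/M)v(t_i,\bar\pi(a))}P_a\sigma P_a ,
\]
and between measurements let it evolve by~\eqref{eq:master}.

At times $t'\in[t_{i-1},t_i)$ use Lemma~\ref{lem:schatten} with $\Gamma+N^d(t'-t_{i-1})v(t_i,\pi)$ in place of $\Gamma$. The added polynomial changes by mass $O(1/(MN))$ under a local rearrangement, because the kernel is smooth. So the pair is admissible. The new term adds $N^dv$ to $\dot\Gamma$. It adds $N\sum_xg_x''$ to $N^2\cL\Gamma$, with $g''_x=O(1/M)$ off-diagonal at $x$, and we include $g''_x$ in $g_x$. Hence $\pm\frac d{dt}\log\|X\|_p\le N^d(r+o(1))$ between measurements.

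At a measurement, $X$ is replaced by $e^{F/2N}\mathcal P(BXB^*)e^{F/2N}$. Here $\mathcal P=\sum_a\mathcal P_a$ and
\[
B=e^{N^d(T/2M)(v(t_i,\bar\pi)-v(t_i,\pi))}\,e^{-F/2N}.
\]
The pinching $\mathcal P$ does not increase $\|\cdot\|_p$ for $p>1$ and does not decrease it for $p<1$. The other factors change $\log\|X\|_p$ by $O(N^{d-1})+o(N^d/M)$. Since $M=o(N)$, these errors add up to $o(N^d)$.

Finally, $\Tr X_s=e^{o(N^d)}$, and $\Tr X_t$ equals the expectation up to a factor $e^{o(N^d)}$. The proof is completed by $0\le\pm(\log\Tr X-\log\|X\|_p)\le\alpha N^d\log2$.
\end{proof}

The next lemma takes the place of the one-block and two-block estimates.

\begin{lemma}\label{lem:repl}
Let $B\in\cA$ be self-adjoint and $\varphi(t,u)$ smooth. There are $k$ and $C$ such that, for every $\eps$ and large $N$,
\[
\sum_x\varphi(t,x/N)\,\tau_xB=N^d\int\varphi\,\hat B(\pi^\eps)\,du-N\cL F'+N\sum_xg'_x+o(N^d).
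\]
Here $F'$ is a self-adjoint $k$-body sum, $g'_x$ is self-adjoint and off-diagonal at $x$, and $|F'|+|\dot F'|+\|g'_x\|\le C\eps$.
\end{lemma}

\begin{proof}
The off-diagonal part of $B$ contributes $N\sum_xg'_x$ with $g'_x=O(1/N)$. So let $B=n_U=\prod_{y\in U}n_y$ with $|U|=m$, so that $\hat B=\rho^m$. Up to $o(1)$, the operator $\pi^\eps(x/N)^m$ is a convex combination of the $\tau_xn_{U'}$, with weights independent of $x$, where $U'$ runs over sets of $m$ distinct sites within distance $C\eps N$ of the origin. Each $n_U-n_{U'}$ is a sum of at most $C\eps N$ terms $s_\beta f-f$, with $f$ a monomial of degree $m$. By~\eqref{eq:exchange} each such term equals $\cL F+g$, where $F$ and $g$ are off-diagonal, bounded, and act on boundedly many sites. Multiply by $\varphi(t,x/N)$ and sum over $x$. The translates of one term meet a given site boundedly often, so the resulting sums have local norm $O(\eps N)$. Division by $N$ gives $F'$ and $g'_x$.
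\end{proof}

Let $\cI_G^\eps$ be $\cI_G$ with $\phi(\rho^\eps)$ and $\chi(\rho^\eps)$ in place of $\phi(\rho)$ and $\chi(\rho)$. It is continuous, and bounded uniformly in $\eps$.

\begin{proposition}\label{prop:exp}
For any initial states, the laws $\mathbb P_N$ are exponentially tight at speed $N^d$. For all smooth $G$ and all smooth vector fields $Y$,
\begin{gather}
\lim_{\eps\to0}\limsup_{N\to\infty}\bigl|N^{-d}\log\mathbb E_N\,e^{N^d\cI_G^\eps}\bigr|=0,\label{eq:mart}\\
\limsup_{N\to\infty}N^{-d}\log\mathbb E_N\,e^{N^d\iint\rho\,\nabla\cdot Y}\le C\iint|Y|^2+1 .\label{eq:energy}
\end{gather}
\end{proposition}

\begin{proof}
Take $F^k,K^{kl},g^k$ from Proposition~\ref{prop:FD}, and $\alpha=\delta\le\frac12$. Derivatives of $G$ are evaluated at $(t,x/N)$. Let $\Gamma=\sum_xGn_x$ and $F_G=\sum_{x,k}\partial_kG\,\tau_xF^k$. By Taylor's formula, $N^2\cL\Gamma$ equals $N\sum_x\nabla G\cdot\tau_xj$ plus a sum over $z$ of bounded off-diagonal operators on $Q_z$. By~\eqref{eq:FD} and a summation by parts,
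\[
N^2\cL\Gamma+N\cL F_G=\sum_x\nabla^2G:\tau_xK+N\sum_xg_x^G+O(N^{d-1}),
\]
where $g_x^G=\sum_k\partial_kG\,\tau_x\Omega\tilde g^k+O(1/N)$ is off-diagonal at $x$. Also $(1-\Pi_x)F_G=\sum_k\partial_kG\,\tau_x\Omega F^k+O(1/N)$. Apply Lemma~\ref{lem:repl} to the finitely many terms of
\[
\sum_x\Bigl[\nabla^2G:\tau_xK+(\gamma\pm C_0\alpha)\Bigl(\sum_k\partial_kG\,\tau_x\Omega F^k\Bigr)^2\pm\frac{C_0}\alpha\Bigl(\sum_k\partial_kG\,\tau_x\Omega\tilde g^k\Bigr)^2\Bigr].
\]
This writes the expression as $N^d\mathsf h_\pm(t,\pi)-N\cL F'+N\sum_xg'_x+o(N^d)$. By~\eqref{eq:Omega} and Proposition~\ref{prop:FD},
\[
\mathsf h_\pm(t,\rho)=\int\bigl[\phi(\rho^\eps):\nabla^2G+\nabla G\cdot\chi(\rho^\eps)\nabla G\bigr]du+O(\delta),
\]
with a constant that depends on $G$ but not on $\delta$ or $\eps$. Choose
\[
F=F_G+F',\qquad g_x=g_x^G+g'_x,\qquad v=-\int\rho\,\partial_tG\,du-\mathsf h_\pm .
\]
The primed terms change $\omega_x^2$ and $g_x^2$ by $O(\eps)$. So $\|\mathcal R_\pm+N^dv\|\le N^d(C_{\delta,G}\,\eps+o(1))$, and Lemma~\ref{lem:weights} applies with both signs. Letting $N\to\infty$, $\eps\to0$ and $\delta\to0$, in this order, gives~\eqref{eq:mart} with the time integral replaced by its Riemann sum.

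For time-independent $G$, the same bound with fixed $\delta$ and $\eps$ gives
\[
\mathbb E_N\exp\Bigl(N^d\int(\rho_t-\rho_s)G\Bigr)\le\exp\bigl(N^d(C_G(t-s)+1)\bigr)
\]
for large $N$ and all measurement times $s<t$. Apply this to large multiples of $\pm G$ and take a union bound over the $O(N^2)$ pairs of times. This controls the modulus of continuity with superexponential probability, and proves exponential tightness. It also allows us to replace Riemann sums by integrals, since the integrands are bounded and uniformly continuous.

For~\eqref{eq:energy}, write $\nabla_kn_0=\cL\bar F^k+\bar g^k$ as in~\eqref{eq:exchange}. Use Lemma~\ref{lem:weights} with $G=0$, $\alpha=\frac12$, $v=\int\rho\,\nabla\cdot Y$ and $F=\sum_{x,k}Y^k\tau_x\bar F^k$. A summation by parts gives $N^dv+N\cL F=N\sum_xg_x+o(N^d)$, with $\|g_x\|+\|\omega_x\|\le C|Y(t,x/N)|+o(1)$. Hence we may take $r(t)=C\int|Y|^2du$.
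\end{proof}

\subsection{Properties of the Macroscopic Action}

Consider the controlled equation
\begin{equation}\label{eq:control}
\dot\rho=\nabla\cdot\bigl(D(\rho)\nabla\rho-2\chi(\rho)E\bigr).
\end{equation}
At $\rho=0$ and $\rho=1$ we give $D$ any value within its bounds; $\nabla\rho$ vanishes almost everywhere on these sets. Every weak solution satisfies $\bA(\rho)\le\iint E\cdot\chi(\rho)E$. Conversely, if $\bA(\rho)<\infty$, then by Riesz' theorem $\rho$ solves~\eqref{eq:control} with equality in this bound, for some $E$ in the closure of smooth gradients for the norm $(\iint E\cdot\chi(\rho)E)^{1/2}$.

In that case $\dot\rho\in L^2(0,T;H^{-1})$, so the usual chain rule holds for $C^2$ functions of $\rho$. Apply it to $f_\delta$ with $f_\delta''=1/\max(\kappa,\delta)$, which can be chosen uniformly bounded, and let $\delta\to0$. This gives
\begin{equation}\label{eq:fisher}
\iint\frac{|\nabla\rho|^2}{\kappa(\rho)}\le C\bigl(1+\bA(\rho)\bigr),
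\end{equation}
with the convention $0/0=0$. So the paths in a level set of $\bA$ are equicontinuous and satisfy $\|\rho^\eps-\rho\|_{L^2}\le C\eps$. On such a set, convergence implies strong $L^2$ convergence, $\cI_G$ is continuous, and $\cI_G^\eps\to\cI_G$ uniformly. In particular the level sets are compact.

\begin{lemma}\label{lem:unique}
For $E\in L^2$, equation~\eqref{eq:control} has at most one weak solution with given initial profile.
\end{lemma}

\begin{proof}
Let $\rho,\rho'$ be two solutions. Let $q_\delta$ be smooth convex approximations of $|\cdot|$ with $q_\delta''\le(2/\delta)\mathbf 1_{[-\delta,\delta]}$. By ellipticity of $D$, Young's inequality and the Lipschitz continuity of $\chi$,
\[
\frac d{dt}\int q_\delta(\rho-\rho')\le C\int q_\delta''(\rho-\rho')\bigl(|D(\rho)-D(\rho')|^2|\nabla\rho'|^2+\delta^2|E|^2\bigr).
\]
Since $D=\chi/\kappa$, we have $|D(\rho)-D(\rho')|\le C\min(1,\delta/\kappa(\rho'))$ when $|\rho-\rho'|\le\delta$. So the first integrand is at most $C|\nabla\rho'|^2/\kappa(\rho')$ and tends to zero pointwise as $\delta\to0$. By~\eqref{eq:fisher} and dominated convergence, $\rho=\rho'$.
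\end{proof}

\subsection{Proof of Theorem~\ref{thm:LDP}}

\emph{Upper bound.} For a path $\rho$ let $\ell(\rho)$ be the limit, as the radius tends to zero, of $\limsup_NN^{-d}\log\mathbb P_N$ of a ball around $\rho$. If $\rho_0\ne\rho^\circ$ then $\ell(\rho)=-\infty$. If $\nabla\rho\notin L^2$, the same follows from~\eqref{eq:energy} and Chebyshev's inequality, on optimising over $Y$. By~\eqref{eq:mart}, $\ell(\rho)\le-\lim_{\eps\to0}\cI_G^\eps(\rho)=-\cI_G(\rho)$ for every $G$. Hence $\ell\le-I$, and exponential tightness gives the bound for closed sets.

\emph{Lower bound for smooth controls.} Fix a smooth $G$. By the upper half of Varadhan's lemma~\cite[Section 4.3]{DZ}, for closed $\mathcal C$,
\begin{equation}\label{eq:varadhan}
\limsup_NN^{-d}\log\mathbb E_N\bigl[e^{N^d\cI_G^\eps};\mathcal C\bigr]\le\sup_{\mathcal C}(\cI_G^\eps-I).
\end{equation}
Suppose that paths $\rho^{(\eps)}$ satisfy $\liminf(\cI_G^\eps-I)(\rho^{(\eps)})\ge0$ along a sequence $\eps\to0$. Then $I(\rho^{(\eps)})$ stays bounded, and every limit point satisfies $\cI_G(\rho)\ge I(\rho)$. Thus $G$ attains the supremum defining $\bA(\rho)$. The first variation shows that $\rho$ solves~\eqref{eq:control} with $E=\nabla G$. By Lemma~\ref{lem:unique} there is only one such path $\rho^G$ starting at $\rho^\circ$, and
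\[
\cI_G^\eps(\rho^{(\eps)})\to I(\rho^G)=\iint\nabla G\cdot\chi(\rho^G)\nabla G .
\]
Such sequences exist, by~\eqref{eq:mart} and~\eqref{eq:varadhan} for the whole space. In particular $\rho^G$ exists.

Let $\mathcal U$ be an open neighbourhood of $\rho^G$, let $\delta>0$, and put $\mathcal C_\eps=\mathcal U^c\cup\{\cI_G^\eps\ge I(\rho^G)+\delta\}$. The preceding argument shows that $\limsup_{\eps\to0}\sup_{\mathcal C_\eps}(\cI_G^\eps-I)<0$. So for small $\eps$ the set $\mathcal C_\eps$ contributes negligibly to~\eqref{eq:mart}, and for large $N$
\[
\mathbb P_N(\mathcal U)\ge e^{-N^d(I(\rho^G)+\delta)}\,\mathbb E_N\bigl[e^{N^d\cI_G^\eps};\mathcal C_\eps^c\bigr]\ge e^{-N^d(I(\rho^G)+2\delta)} .
\]

\emph{Approximation.} It remains to approximate a path with $I(\rho)<\infty$ by paths $\rho^G$, without increasing the action in the limit. Suppose first that $\rho$ is bounded away from $0$ and $1$. Then its optimal control $E$ is an $L^2$ limit of smooth gradients $\nabla G_k$. The paths $\rho^{G_k}$ have bounded action, and every limit point solves~\eqref{eq:control}. By Lemma~\ref{lem:unique}, $\rho^{G_k}\to\rho$, and then $I(\rho^{G_k})\to I(\rho)$.

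In general, let $\bar\rho$ be the solution of~\eqref{eq:hydro}. By the maximum principle it is bounded away from $0$ and $1$, and so is $\rho^\lambda=(1-\lambda)\rho+\lambda\bar\rho$ for $\lambda\in(0,1)$. Let $J=-D(\rho)\nabla\rho+2\chi(\rho)E$, $\bar J=-D(\bar\rho)\nabla\bar\rho$ and $J^\lambda=(1-\lambda)J+\lambda\bar J$. Then
\[
I(\rho^\lambda)\le\frac14\iint\bigl|\chi(\rho^\lambda)^{-1/2}\bigl(J^\lambda+D(\rho^\lambda)\nabla\rho^\lambda\bigr)\bigr|^2 .
\]
The map $(\xi,\rho)\mapsto|\xi|^2/\kappa(\rho)$ is jointly convex. So the integrand is at most
\[
C\frac{|J|^2+|\nabla\rho|^2}{\kappa(\rho)}+C\lambda\frac{|\nabla\bar\rho|^2}{\kappa(\bar\rho)},
\]
which is integrable by~\eqref{eq:fisher}. As $\lambda\to0$ the integrand converges to $4E\cdot\chi(\rho)E$. On $\{\rho\in\{0,1\}\}$ this follows from the last bound, since $J=\nabla\rho=0$ there. Hence $\limsup I(\rho^\lambda)\le I(\rho)$. \hfill$\square$

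\subsection{Proof of Theorem~\ref{thm:hydro}}

The case $G=0$ above shows that~\eqref{eq:hydro} has a unique weak solution, for every $\rho^\circ\in\mathcal M$, and that it is the only zero of $I$. Projecting $\sigma_0^N$ onto the configurations in a slowly shrinking neighbourhood of $\rho^\circ$, and normalising, changes it by $o(1)$ in trace norm. The evolution contracts this norm, so we may assume the hypothesis of Theorem~\ref{thm:LDP}.

Take $T=t$, $M=\lceil\log N\rceil$ and cells with sides of order $\sqrt N$. The number $m$ of outcomes of one measurement satisfies $m^{M+1}=e^{o(N^d)}$. Every $\sigma\ge0$ satisfies the pinching inequality $\sigma\le m\sum_aP_a\sigma P_a$~\cite{Hay}, and the evolution preserves positivity. So a final outcome is at most $m^{M+1}$ times more likely without the earlier measurements than with them. By the upper bound in Theorem~\ref{thm:LDP}, outcomes outside a neighbourhood of $\rho_t$ have exponentially small probability. \hfill$\square$

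\subsection{Proof of Theorem~\ref{thm:Fick}}

Write $\langle B\rangle_N=\Tr\sigma^NB$, and define $d_x$ as in~\eqref{eq:hell} with $\nu=\sigma^N$. We first show that
\begin{equation}\label{eq:diss}
\sum_xd_x^2\le C/N .
\end{equation}
Let $\bar\sigma$ be the diagonal product state whose chemical potential interpolates linearly between those of $\rho_-$ and $\rho_+$. Let $\mathcal S$ denote the quantum relative entropy, and let $\sigma_t>0$ evolve by $\cL_N^\dagger$. Each reservoir term preserves $\bar\sigma$, so its contribution to $\frac d{dt}\mathcal S(\sigma_t|\bar\sigma)$ is non-positive~\cite{Spohn}. Hence
\[
\frac d{dt}\mathcal S(\sigma_t|\bar\sigma)\le-\frac\gamma2\sum_x\mathcal S(\sigma_t|Z_x\sigma_tZ_x)+\frac CN\Bigl|\sum_z\Tr\sigma_t\tau_zj\Bigr| .
\]
Use $\mathcal S(\sigma|\sigma')\ge\|\sqrt\sigma-\sqrt{\sigma'}\|_2^2$ and~\eqref{eq:hell}. Start from $(1-\lambda)\sigma^N+\lambda\bar\sigma$, integrate over $t\in[0,1]$ and let $\lambda\to0$. This gives $\sum_xd_x^2\le CN^{-1}\sum_xd_x$, and~\eqref{eq:diss} follows.

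Next we identify local limits. Consider a limit point of $\sigma^N$ seen from the left end, from the right end, or from a uniformly chosen site. By~\eqref{eq:diss} it vanishes on off-diagonal operators. The reservoir terms map off-diagonal operators to off-diagonal operators. So stationarity and~\eqref{eq:exchange} show that the limit is an exchangeable measure. By de Finetti's theorem it is a mixture of the $\mu_\rho$. At the left end, stationarity applied to $n_1\cdots n_r$ gives $\langle n_1\cdots n_r\rangle=\rho_-\langle n_2\cdots n_r\rangle$ in the limit, so the limit is $\mu_{\rho_-}$. At the right end it is $\mu_{\rho_+}$.

Stationarity applied to $\sum_y(N-y)n_y$ gives $(N-1)\mathcal J_N=\sum_z\langle\tau_zj\rangle_N$. The terms within a fixed distance of the ends are $o(1)$. In the others insert~\eqref{eq:FD}. The terms $\cL F$ have zero expectation and the gradients telescope, so
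\[
(N-1)\mathcal J_N=\hat K(\rho_-)-\hat K(\rho_+)+\sum_x\langle\tau_x\Omega\tilde g\rangle_N+o(1),
\]
where $x$ stays at a fixed distance from the ends. By~\eqref{eq:hell} and~\eqref{eq:diss}, the sum is at most $C\bigl(N^{-1}\sum_x\langle\tau_x(\Omega\tilde g)^2\rangle_N\bigr)^{1/2}$ in absolute value. By~\eqref{eq:Omega} and the description of the limit points, its upper limit is at most $C\delta$. Since $|\hat K-\phi|\le C\delta$ and $\delta$ is arbitrary, $N\mathcal J_N\to\phi(\rho_-)-\phi(\rho_+)$. \hfill$\square$

\end{document}
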